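\documentclass{amsart}
\allowdisplaybreaks[4]
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\del}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Universal Bounds in Homogenization]{Universal Bounds on Convergence to the Homogenized Limit of Parabolic Equations with Random Coefficients}
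\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study parabolic equations in divergence form whose coefficients are uniformly elliptic and stationary in space and time, with no assumption of mixing or ergodicity. Homogenization can then be arbitrarily slow, but we show that it obeys quantitative bounds which are uniform over all such environments. The averaged solution has bounded variation in the scale parameter, and there are corresponding point-wise estimates on the averaged Green's function and its gradient. The quenched central limit theorem holds with $O(\del^{-2})$ fluctuations of size $\del$, and this order is optimal. We also prove that the Green--Kubo integral always converges absolutely, and that the quenched law of the diffusion observed at the times $4^k$ is equivalent to a Gaussian measure.
\end{abstract}

\maketitle

\section{Introduction.}
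Suppose that $\R^{d+1}$, $d\ge1$, acts on a standard probability space $(\Om,\mathcal F,P)$ by a jointly measurable group of measure preserving maps $\tau_z$, $z=(x,t)$. We write $\langle\cdot\rangle$ for expectation and $\|\cdot\|$ for the norm of $L^2(\Om)$, and we identify a random variable $X$ with the stationary field $X(z)=X\circ\tau_z$. By an \emph{environment} we mean a random real $d\times d$ matrix $\ba$, not necessarily symmetric, such that
\be\label{ell}
p\cdot\ba p\ge\la|p|^2,\qquad |\ba p|\le\La|p|,\qquad p\in\R^d,
\ee
for constants $0<\la\le\La$. Our subject is the equation
\be\label{pde}
Hu\ :=\ \pa_tu-\na\cdot\ba(x,t)\na u\ =\ 0,\qquad x\in\R^d.
\ee
Let $G(x,t;y,s)$ be its Green's function. Put $g(x,t)=G(x,t;0,0)$, and let $G_\ba=\langle g\rangle$ be the averaged Green's function. When $\ba$ is a constant symmetric matrix $A$ we denote $g$ by $\Ga_A$. For $f\in C_c^\infty(\R^d)$ let $u_\ve$ be the solution of (\ref{pde}) with initial data $f(\ve x)$. Constants $C,c,\ga>0$ depend only on $d,\la,\La$ unless we say otherwise.

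In an ergodic environment $u_\ve(x/\ve,t/\ve^2)$ converges as $\ve\to0$ to the solution of an equation with a constant matrix $\ba_{\rm hom}$ \cite{zko,loy}. Conlon and Fahim \cite{cf} asked how fast this happens. They considered the lattice version of (\ref{pde}) in two environments, one independent and one given by a massive field theory. In both they obtained a rate $\ve^\al$ for the averaged solution, together with point-wise estimates on the averaged Green's function and its first two differences. Armstrong, Bordas and Mourrat \cite{abm} later proved quenched rates under finite range of dependence, and Lau \cite{lau} studied how these depend on $\La/\la$. Under a spectral gap inequality, error estimates and expansions of the Green's function are given in \cite{gx,pwx}. For averaged Green's functions of elliptic equations see \cite{b18,cd}.

All these results rest on a quantitative mixing hypothesis. For general environments there are scale invariant upper bounds \cite{dd,dks} and qualitative theorems \cite{bcf}, and no rate of convergence can hold. The ergodic theorem has no rate either \cite{kr}. It does however have a quantitative form which is valid in every dynamical system, namely the variation and jump inequalities of \cite{b89,jkrw}, which go back to L\'epingle \cite{le}. We shall show that the same is true of homogenization. Nothing beyond stationarity and (\ref{ell}) is assumed in what follows. We work on $\R^d$, where dilations are exact, and do not treat the lattice equation.

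Our first theorem says that the averaged solution travels a bounded distance as $\ve$ runs over all scales.
\begin{theorem}\label{T1}
For every environment, $f\in C_c^\infty(\R^d)$ and $t>0$,
\be
\int_0^\infty\sup_{x\in\R^d}\Big|\frac{\pa}{\pa\ve}\langle u_\ve(x/\ve,t/\ve^2)\rangle\Big|\,d\ve\ \le\ C\int_{\R^d}(1+t|\xi|^2)^2|\hat f(\xi)|\,d\xi .
\ee
\end{theorem}

Without averaging one has to count fluctuations. For a function $u$ on an ordered set, let $N_\del(u)$ be the supremum of those $n$ for which there are $s_1<t_1\le s_2<t_2\le\dots\le s_n<t_n$ with $|u(t_i)-u(s_i)|>\del$ for all $i$. Let $V_r(u)$ be the supremum of $(\sum_i|u(t_i)-u(s_i)|^r)^{1/r}$ over all such sequences. A \emph{cube of side $R$} is a translate of $[0,R)^d\times[0,R^2)$. Given $f\in C_c^\infty(\R^d)$ and $z=(y,s)$, put
\be
\mu_t^z=\int G(y+x,s+t;y,s)f(x/\sqrt t)\,dx,\qquad \mu_t=\mu_t^0 .
\ee
Thus $\mu_t$ is the quenched expectation of $f(X_t/\sqrt t)$, where $X_t$ is the diffusion with transition density $G$ and $X_0=0$.
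\begin{theorem}\label{T2}
There are $c,C$ depending only on $d,\la,\La,f$ such that for every environment, $\del>0$ and $2<r\le3$,
\be\label{jump}
\big\langle\exp[c\del^2N_\del(\mu_t:t>0)]\big\rangle\le2,\qquad \big\langle V_r(\mu_t:t>0)^r\big\rangle\le\frac C{r-2}.
\ee
In fact, for every deterministic measurable field $\ba(x,t)$ satisfying (\ref{ell}) and every cube $Q$ of side $R$,
\be\label{jumpdet}
\frac1{|Q|}\int_Q\exp\big[c\del^2N_\del(\mu^z_t:0<t\le R^2)\big]\,dz\ \le\ 2 .
\ee
\end{theorem}
The power $\del^2$ is optimal, as we show in \S7. If $\ba$ depends only on time, then $\mu_t$ is a smooth function of $t^{-1}\int_0^t\ba(s)ds$, and we are back in the setting of \cite{b89,jkrw}.

We turn to point-wise estimates of the kind proved in \cite[Theorem 1.3]{cf}. At each scale the Green's function is compared with a Gaussian whose covariance is random.
\begin{theorem}\label{T3}
For every environment there are numbers $\beta_k\ge0$ and random symmetric matrices $A_k$, $k\in\Z$, with $\frac\la2I_d\le A_k\le CI_d$ and
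\be\label{sum}
\sum_{k\in\Z}\beta_k^2\le C,\qquad \langle N_\del(A_k:k\in\Z)\rangle\le C\del^{-2},
\ee
such that for $4^k\le t\le4^{k+1}$, $x\in\R^d$, $j=0,1$ and $C^2$ functions $\varphi$,
\begin{align}
\|g(x,t)-\Ga_{A_k}(x,t)\|&\le C\beta_k\,t^{-d/2}e^{-\ga|x|^2/t},\label{pq}\\
|\na^jG_\ba(x,t)-\na^j\langle\Ga_{A_k}(x,t)\rangle|&\le C\beta_k^2\,t^{-(d+j)/2}e^{-\ga|x|^2/t},\label{pa}\\
|\langle\varphi(A_{k+1})\rangle-\langle\varphi(A_k)\rangle|&\le C\beta_k^2\|\varphi\|_{C^2}.\label{pc}
\end{align}
As $k\to\infty$ the $A_k$ converge almost surely to a translation invariant matrix $A_\infty$, and $G_{\rm hom}=\langle\Ga_{A_\infty}\rangle$ satisfies
\be\label{ph}
|\na^jG_\ba(x,t)-\na^jG_{\rm hom}(x,t)|\ \le\ C\Big(\sum_{i\ge k}\beta_i^2\Big)t^{-(d+j)/2}e^{-\ga|x|^2/t}.
\ee
\end{theorem}
In the ergodic case $A_\infty$ is therefore the symmetric part of $\ba_{\rm hom}$. The $\beta_k$ are defined in (\ref{beta}) in terms of correctors. They depend on the environment, whereas the bound on their square sum does not. Inequality (\ref{ph}) is false for $j=2$ (see \S7).

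Summability has consequences which we believe to be new even as qualitative statements about ergodic environments. The first strengthens convergence to a Gaussian law to absolute continuity.
\begin{theorem}\label{T4}
For every environment and almost every $\om$, the quenched law of $(X_{4^k})_{k\ge0}$ is mutually absolutely continuous with the law of a centered Gaussian sequence with independent increments. The first term of this sequence has covariance $2A_0(\om)$, and its increments have covariances $6\cdot4^kA_k(\om)$, $k\ge0$.
\end{theorem}
The second concerns the quenched mean $m(t)=\int xg(x,t)dx$ and the averaged second moment $\Sigma(t)=\int x\otimes x\,G_\ba(x,t)dx$. The matrix $\frac12\Sigma''$ is the velocity autocorrelation function. We write $\sym$ for the symmetric part of a matrix.
\begin{theorem}\label{T5}
For every environment $\Sigma'$ is absolutely continuous on $(0,\infty)$, and
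\be
\int_0^\infty\big(\|m'(t)\|^2+|\Sigma''(t)|\big)dt\le C,\qquad \langle A_\infty\rangle=\langle\sym\ba\rangle+\frac12\int_0^\infty\Sigma''(t)\,dt .
\ee
\end{theorem}
For symmetric time-independent coefficients this follows from the spectral theorem, as in \cite{kv}. In general the environment seen from the particle is not reversible, and energy estimates give only a logarithmically divergent bound.

The substitute for mixing in our proofs is the local $T(b)$ argument which solved the Kato square root problem \cite{ahlmt}, and which was extended to time-dependent coefficients in \cite{aen,aten}. The Carleson measure of that theory is the square of the regularized corrector of homogenization. In \S2 we run the argument in a form which also controls the flux and the jumps of its averages. The test function, stopping time and decomposition into sectors used there come from \cite{ahlmt}. A related idea in homogenization, due to Armstrong and Smart \cite{as}, is to bound the error at a given scale by increments of a monotone quantity.

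In \S3 we use a two scale expansion with a flux corrector, in the spirit of \cite{gs,abm}. It is essential that the error be linear in $\beta_k$, since any loss in the exponent would destroy summability, and we achieve this by means of the semigroup property. In \S4 we show that all terms linear in $\beta_k$ cancel on averaging. As in \cite{dd}, we use stationarity to write $G_\ba$ in terms of a forward and a backward Green's function. Theorems \ref{T1} and \ref{T2} are proved in \S5, and Theorems \ref{T4} and \ref{T5} in \S6.

\section{Correctors and a Square Function Estimate}
Here we construct $A_k$ and $\beta_k$ and prove (\ref{sum}). We put $|z|=|x|+|t|^{1/2}$, write $(u)_Q$ for the average of $u$ over $Q$, and let $\mathcal D_k$ be the dyadic cubes of side $2^k$. The adjoint of $H$ is $H^*=-\pa_t-\na\cdot\ba^T\na$.

We need the following parts of the Nash--Aronson theory \cite{ar}, which hold for both $H$ and $H^*$. The function $G$ is positive, has integral $1$ in $x$ and in $y$, satisfies the Chapman--Kolmogorov equation, and is bounded by $C(t-s)^{-d/2}e^{-c|x-y|^2/(t-s)}$. Solutions of $Hu=f$ with $f$ bounded satisfy the interior H\"older estimate with an exponent $\al=\al(d,\la,\La)\in(0,1)$. By Caccioppoli's inequality it follows that
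\be\label{gradg}
\int_{r^2}^{4r^2}\!\!\int e^{c|x|^2/r^2}|\na g|^2\,dx\,dt\le Cr^{-d},\qquad r>0 .
\ee
For a cube $Q$ of side $R$ and center $(x_Q,t_Q)$, let $\varpi_Q=\exp[-c|x-x_Q|/R-c|t-t_Q|/R^2]$ with $c$ small. Suppose $w$ has polynomial growth and $(R^{-2}+H)w=f_0+\na\cdot f_1$ on $\R^{d+1}$. Testing with $\varpi_Qw$ gives
\be\label{energy}
\int\varpi_Q\big(R^{-2}w^2+|\na w|^2\big)\le C\int\varpi_Q\big(R^2f_0^2+|f_1|^2\big).
\ee

The corrector at scale $R=2^k$ is the stationary row vector $\Phi_k$ defined by
\[
\Phi_k(x,t)p=R^{-2}\int_{-\infty}^te^{-(t-s)/R^2}\int G(x,t;y,s)\,p\cdot(y-x)\,dy\,ds,\qquad p\in\R^d.
\]
It solves
\be\label{corr}
R^{-2}\Phi_kp+H(p\cdot x+\Phi_kp)=0 .
\ee
We put $F_k=\ba(I_d+\na\Phi_k)$ and $Z_k=(I_d+\na\Phi_k,F_k)$, and define $\Phi_k^*,F_k^*,Z_k^*$ in the same way from $H^*$. The Gaussian, H\"older and Caccioppoli estimates give, for every realization and every cube $Q$ of side $r$,
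\be\label{bdd}
|\Phi_k|\le C2^k,\qquad (|Z_k|^2)_Q\le C(1+2^k/r)^{2-2\al}.
\ee
If we apply (\ref{energy}) to $\Phi_{k+1}-\Phi_k$ and take expectations, we obtain
\be\label{incr}
\|Z_{k+1}-Z_k\|\le C2^{-k}\|\Phi_k\| .
\ee

We shall use three simple facts about jumps. First, $N_\del(u+u')\le N_{\del/2}(u)+N_{\del/2}(u')$. Second, $\del^2N_\del(u)\le V_2(u)^2\le4\sum|u_k|^2$ for a sequence. Third, for a martingale $M$ the expectation of $\del^2N_\del(M)$ is at most $4\sup_n\|M_n\|_{L^2}^2$. To see the last, stop $M$ each time it has moved by more than $\del/2$, and use orthogonality of the increments.

\begin{proposition}\label{P1}
Let $\Theta$ be a finite vector measure of compact support in $\R^{d+1}$, and define $\Theta_k$ by $\hat\Theta_k(\xi,\theta)=\hat\Theta(2^k\xi,4^k\theta)$. Assume that $\sum_k|\hat\Theta_k|^2$ is bounded. For $Q\in\mathcal D_k$ put $F_Q=(F_k)_Q$. Then for every realization and every dyadic cube $Q_0$,
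\begin{gather}
\sum_k\sum_{Q\in\mathcal D_k,\,Q\subset Q_0}\int_Q\big(4^{-k}|\Phi_k|^2+|\Theta_k*Z_k|^2\big)\le C_\Theta|Q_0|,\label{car}\\
\int_{Q_0}N_\del(F_Q:z\in Q\subset Q_0)\,dz\le C\del^{-2}|Q_0| .\label{carj}
\end{gather}
The same holds for the starred quantities.
\end{proposition}
\begin{proof}
The last assertion follows from the others by reflection. We first construct a test function for $Q_0$, which by scaling we may take to be $[0,1)^{d+1}$. Let $\bfe$ be a unit vector, and let $\eta\in C_c^\infty$ equal $1$ on $[-1,2]^{d+1}$. Set
\[
\psi=\eta\,(\bfe\cdot x+\Phi_{-n}\bfe),\qquad W=(\na\psi,\ba\na\psi),\qquad p_Q=(\na\psi)_Q .
\]
By (\ref{bdd}) we have $\int_{Q_0}|\na\psi|^2\le C_0^2$ uniformly in $n\ge0$, and $|p_{Q_0}-\bfe|\le C2^{-n}$. We fix $n$ so that the last bound is at most $1/4$. By (\ref{corr}), $H\psi=h_0+\na\cdot h_1$, where $h_1=0$ on $(-1,2)^{d+1}$ and $\psi,W,h_0,h_1$ have $L^2$ norm at most $C$. The Fourier transform of this equation gives $|\theta||\hat\psi|\le|\hat h_0|+|\xi|(|\hat h_1|+|\hat W|)$. Hence
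\be\label{rhopsi}
\int\rho^2|\hat\psi|^2\le C,\qquad\text{where }\rho=|\xi|+|\theta|^{1/2}.
\ee

For $Q\in\mathcal D_k$ and $R=2^k$ put $\ell_Q=(\psi)_Q+p_Q\cdot(x-x_Q)$ and
\[
\epsilon_Q^2=\frac1{|Q|}\int\varpi_Q\big(R^{-2}|\psi-\ell_Q|^2+R^2h_0^2+|h_1|^2\big).
\]
We claim that
\be\label{dor}
\sum_{Q\subset Q_0}\epsilon_Q^2|Q|\le C .
\ee
The terms in $h_0$ and $h_1$ contribute $CR^2$ and $Ce^{-c/R}$ at scale $R\le1$. The remaining term is estimated as in Dorronsoro's theorem \cite{do}. Consider the seminorm $U_k$ given by $U_k(\psi)^2=\sum_{Q\in\mathcal D_k}R^{-2}\int\varpi_Q|\psi-\ell_Q|^2$. Let $\psi_j$ be the part of $\psi$ with frequencies $2^{-j}\le\rho<2^{1-j}$, and let $n_j=\|\rho\hat\psi_j\|_{L^2}$. If $k\le j$, Poincar\'e's inequality on the dilates of $Q$ gives
\[
U_k(\psi_j)\le C\big(R\|\na^2\psi_j\|_{L^2}+R\|\pa_t\psi_j\|_{L^2}+R^2\|\pa_t\na\psi_j\|_{L^2}\big)\le C2^{k-j}n_j .
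\]
If $k>j$ we use the divergence theorem and the trace inequality in the form $|Q||(\na\psi_j)_Q|^2\le C\int_Q(R^{-2}\psi_j^2+R^{-1}|\psi_j||\na\psi_j|)$. This gives $U_k(\psi_j)\le C2^{(j-k)/2}n_j$. Now (\ref{dor}) follows from (\ref{rhopsi}) and Young's inequality for sequences.

The function $w=\psi-\ell_Q-\Phi_kp_Q$ solves $(R^{-2}+H)w=R^{-2}(\psi-\ell_Q)+H\psi$. Therefore (\ref{energy}) yields
\be\label{comp}
\int\varpi_Q\big(R^{-2}|\Phi_kp_Q|^2+|Z_kp_Q-W|^2\big)\le C\epsilon_Q^2|Q| .
\ee
This controls the corrector in the single direction $p_Q$, and we use a stopping time to keep that direction close to $\bfe$.

Let $K=8C_0^2+2$. Let $Q_i$ be the maximal dyadic subcubes $Q$ of $Q_0$ for which $p_Q\cdot\bfe<1/2$ or $|p_Q|>K$. They are proper subcubes. Call a subcube of $Q_0$ \emph{good} if it lies in no $Q_i$. If $\sigma=1-\sum|Q_i|$, then
\[
3/4\le p_{Q_0}\cdot\bfe\le1/2+C_0^2/K+C_0\sqrt\sigma ,
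\]
so $\sigma\ge\sigma_0:=(8C_0)^{-2}$. We restrict $\bfe$ to a finite $1/(4K)$-net of the unit sphere. Let $q$ be a seminorm on $\R^d$ whose square is a quadratic form, and let $|q|$ be its maximum on the sphere. Say that $q$ has \emph{type} $\bfe$ if the maximum is attained at some $v$ with $|v-\bfe|\le1/(4K)$. Every $q$ has a type. Since $q(p)\ge|q||p\cdot v|$, we have
\be\label{type}
|q|\le4q(p_Q)\qquad\text{if $q$ has type $\bfe$ and $Q$ is good.}
\ee

To prove (\ref{car}), let $q_Q(p)^2=(4^{-k}|\Phi_kp|^2+|\Theta_k*Z_kp|^2)_Q$. By (\ref{comp}) we have $q_Q(p_Q)^2\le C\epsilon_Q^2+2(|\Theta_k*W|^2)_Q$. So by (\ref{dor}), (\ref{type}) and Plancherel's theorem, the sum of $|q_Q|^2|Q|$ over good cubes of type $\bfe$ is at most $C|Q_0|$. Let $M_l$ be the supremum over all $Q_0$ of $|Q_0|^{-1}\sum|q_Q|^2|Q|$, where the sum is over cubes of type $\bfe$ in the first $l$ generations of $Q_0$. Then $M_0=0$ and $M_l\le C+(1-\sigma_0)M_{l-1}$. Hence $M_l\le C/\sigma_0$, and summing over $\bfe$ gives (\ref{car}).

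To prove (\ref{carj}), give a pair $Q'\subset Q$ the type of the seminorm $|(F_Q-F_{Q'})p|$. By (\ref{comp}) we have $|F_Qp_Q-(\ba\na\psi)_Q|\le C\epsilon_Q$ for every $Q\subset Q_0$, and by (\ref{bdd}) we have $|F_Q|\le C$. So if the pair has type $\bfe$ and $Q$ is good, then
\[
|F_Q-F_{Q'}|\le4|(F_Q-F_{Q'})p_Q|\le C\big(|(W)_Q-(W)_{Q'}|+\epsilon_Q+\epsilon_{Q'}\big).
\]
The averages $(W)_Q$ form a martingale bounded in $L^2(Q_0)$. By this and (\ref{dor}), the maximal number of jumps of type $\bfe$ whose larger cube is good has integral at most $C\del^{-2}|Q_0|$. Every other jump takes place inside some $Q_i$. The same recursion now gives (\ref{carj}).
\end{proof}

The translations form a strongly continuous unitary group on $L^2(\Om)$. We therefore regard functions of $(\xi,\theta)$ as operators on $L^2(\Om)$, with $\na$ and $\pa_t$ acting as $i\xi$ and $i\theta$. With $\nu(s)=\min(s,1/s)^{1/2}$ we define
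\be\label{beta}
b_k=\|\nu(2^k\rho)(Z_k,Z_k^*)\|+\|\nu(2^k|\xi|)(Z_k,Z_k^*)\|,\qquad \beta_k=\sum_{j\in\Z}2^{-|j-k|/2}b_j .
\ee
Note that $b_k\le\beta_k$ and $\beta_j\le2^{|j-k|/2}\beta_k$.

Fix smooth even probability densities $\zeta'$ on $\R^d$ and $\zeta''$ on $\R$. We take their supports so small that $\zeta=\zeta'(x)\zeta''(t)$ has $\hat\zeta\ge1/2$ for $\rho\le2$, and we let $\zeta_k$ be its dilates. Put
\[
\bar F_k=\zeta_k*F_k,\qquad \bar F_k^*=\zeta_k*F_k^*,\qquad B_k=\sym\bar F_k^*,\qquad A_k=\Pi B_k .
\]
Here $\Pi$ is the nearest point projection onto the convex set $\cK$ of symmetric matrices between $\frac\la2I_d$ and $C_1I_d$. The constant $C_1\ge\La$ is a bound for $|B_k|$ given by (\ref{bdd}).

\begin{proposition}\label{P2}
The inequalities (\ref{sum}) hold.
\end{proposition}
\begin{proof}
Take $\Theta=(\na\zeta,\pa_t\zeta)$, and let $P_j$ be the spectral projection on $2^{-j}\le\rho<2^{1-j}$. Then $\|P_jZ_j\|\le C\|\Theta_j*Z_j\|$. Taking expectations in (\ref{car}) and using (\ref{incr}), we see that $\|P_jZ_j\|$ and $\|Z_{j+1}-Z_j\|$ have $\ell^2$ norm at most $C$. Moreover
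\[
\|\nu(2^k\rho)Z_k\|\le C\sum_j2^{-|j-k|/2}\Big(\|P_jZ_j\|+\sum_{\min(j,k)\le i<\max(j,k)}\|Z_{i+1}-Z_i\|\Big).
\]
By Young's inequality the left side also has $\ell^2$ norm at most $C$. To treat $\nu(2^k|\xi|)$ we argue in the same way with $\Theta=\na\zeta'(x)\del(t)$. Thus $\sum b_k^2\le C$, and hence $\sum\beta_k^2\le C$.

If $z\in Q\in\mathcal D_k$, then $\bar F_k^*(z)-F^*_Q$ is obtained from $F_k^*$ by a multiplier bounded by $C\nu(2^k\rho)^2$. Its norm is therefore at most $C\beta_k$. Taking expectations in (\ref{carj}) and using stationarity, we get $\langle N_\del(\bar F_k^*:k\le k_0)\rangle\le C\del^{-2}$ for every $k_0$. Since $\Pi$ is Lipschitz, the result follows.
\end{proof}

Replacing $\ba(x,t)$ by $\ba(2^kx,4^kt)$ shifts all indices by $k$. It will therefore suffice to prove estimates for $k=0$, and we omit the subscript $0$. We introduce
\[
[X]=\|\nu(\rho)X\|,\qquad \{Y\}=\|\nu(\rho)^{-1}Y\|,\qquad\text{so that}\quad |\langle XY\rangle|\le[X]\{Y\},\quad\|Y\|\le\{Y\}.
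\]
The flux correctors $S,S^*$ are the stationary matrices defined by
\be\label{S}
(1+\pa_t-\Delta)S=F-\bar F,\qquad(1-\pa_t-\Delta)S^*=F^*-\bar F^* .
\ee
By the Lipschitz norm of a function we mean its supremum plus its Lipschitz constant.

\begin{lem}\label{L1}
(a) If $Y$ is an entry of $\Phi,S,\na S,\Phi^*,S^*$ or $\na S^*$, then $\{Y\}\le C\beta$.

(b) We have $P(A\ne B)\le C\beta^2$, $\|Z_1-Z\|+\|A_1-A\|\le C\beta$, and
\[
\|A(z)-A\|+\|B(z)-A\|+\|\sym\bar F(z)-A\|\le C(1+|z|)\beta .
\]

(c) Let $\varphi,\varphi'$ be functions on $\cK$ of Lipschitz norm at most $1$. Let $X$ be $1$ or an entry of $Z$, and let $X'$ be $\varphi'(A)$ or an entry of $B$. Then for all $z,z'$,
\[
[\varphi(A(z'))X]\le C\beta,\qquad|\langle\varphi(A(z'))(X'(z)-X')\rangle|\le C(1+|z|)\beta^2 .
\]
\end{lem}
\begin{proof}
Equation (\ref{corr}) can be written as $(1+\pa_t-\Delta)\Phi=\na\cdot(F-I_d-\na\Phi)$. Together with (\ref{S}), this shows that each $Y$ is obtained from $Z$ or $Z^*$ by a multiplier bounded by $C\nu(\rho)^2$. This proves (a).

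Let $D(X)=\|\min(\rho,1)^{1/2}X\|$. Then $[X]\le D(X)$, and by the spectral theorem
\begin{gather*}
D(X)^2\simeq\int_{|z|\ge1}\|X(z)-X\|^2\frac{dz}{|z|^{d+3}},\qquad\|X(z)-X\|\le C(1+|z|)D(X),\\
|\langle X'(X(z)-X)\rangle|\le C(1+|z|)D(X)D(X').
\end{gather*}
The first formula shows that $D$ obeys the chain rule for Lipschitz functions, and the product rule for bounded variables. Since $D(\zeta*X)\le C[X]$, each of $\bar F,B,A,\varphi(A(z'))$ has $D\le C\beta$. This gives the second inequality of (c), and the first when $X=1$.

For an entry $X$ of $Z$, write $X=X_0+X_1$ with $X_0=\zeta*X$. Since $X_0$ is bounded, $D(\varphi(A(z'))X_0)\le C\beta$. Also $\|(1+\rho)^{-1/2}X_1\|\le C\beta$. Now
\[
\|(1+\rho)^{1/2}X\|^2\simeq\|X\|^2+\int_{|z|\le1}\|X(z)-X\|^2\frac{dz}{|z|^{d+3}},
\]
and $A(z)$ is a Lipschitz function of $z$ with constant $C$. So multiplication by $\varphi(A(z'))$ is bounded in this norm, and hence in the dual norm $\|(1+\rho)^{-1/2}\cdot\|$. As $\nu(\rho)^2\le2/(1+\rho)$, we obtain (c).

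For (b), take unit vectors $p,p'$ and put $u=\Phi p$, $u'=\Phi^*p'$. Let $\kappa_0$ be the $L^2$ norm of $(\Phi,\Phi^*)$ on the support of $\zeta$, so that $\|\kappa_0\|\le C\beta$. Integrate the identity $(p'+\na u')\cdot Fp=(p+\na u)\cdot F^*p'$ against $\zeta$ and use the corrector equations. The result is
\[
p'\cdot\bar Fp-p\cdot\bar F^*p'=\int\na\zeta\cdot(u'Fp-uF^*p')-\int uu'\pa_t\zeta=O(\kappa_0).
\]
Testing the equation for $u'$ with $\zeta u'$ gives $\int\zeta\na u'\cdot F^*p'=O(\kappa_0)$. Therefore, by Jensen's inequality,
\[
p'\cdot Bp'\ge\la\int\zeta|p'+\na u'|^2-C\kappa_0\ge\la-C\kappa_0 .
\]
Thus $A=B$ unless $\kappa_0\ge c$, and $\|\sym\bar F-B\|\le C\beta$. The dependence on $z$ is controlled by $D$. Finally we use (\ref{incr}) and the identity $\bar F_1^*-\bar F^*=\zeta_1*(F_1^*-F^*)+(\zeta_1-\zeta)*F^*$.
\end{proof}

\section{Two Scale Expansion of the Green's Function}
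Our aim now is to estimate $E=g-\Ga_A$ to first order in $\beta$. We let $J$ denote an arbitrary compact subinterval of $(0,\infty)$, on which constants may depend. The letter $Y$ stands for the fields of Lemma \ref{L1}(a).

The reversed environment $\ba(-z)^T$ has Green's function
\[
\tilde g(z)=G(0;-z)=g(z)\circ\tau_{-z},
\]
and corrector $\tilde\Phi(z)=-\Phi^*(-z)$. In this section we use only that $A_k\in\cK$, together with (\ref{bdd}), Lemma \ref{L1}(a) and the norm bounds of Lemma \ref{L1}(b). These are invariant under reversal. Hence \emph{every result of this section also holds for} $\tilde E=\tilde g-\Ga_A$.

For a smooth function $u$ let $w=u+\Phi^j\pa_ju+S^{ij}\pa_{ij}u$, with summation over repeated indices. A direct computation from (\ref{corr}) and (\ref{S}) gives
\be\label{two}
Hw=\pa_tu-\bar F(z):\na^2u+f_0+\na\cdot f_1,
\ee
where
\begin{align*}
f_0&=\Phi^j(\pa_t-1)\pa_ju+S^{ij}(\pa_t-1)\pa_{ij}u-\na S^{ij}\cdot\na\pa_{ij}u,\\
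f_1&=\na S^{ij}\,\pa_{ij}u-\ba\big(\Phi^j\na\pa_ju+\na(S^{ij}\pa_{ij}u)\big).
\end{align*}
The same formula holds for $H^*$, with starred correctors and with $-\pa_t,\ba^T$ in place of $\pa_t,\ba$.

Let $T\in J$. We consider random functions $h$ on $\R^d$ which satisfy
\be\label{test}
\sum_{j\le4}|\na^jh(x)|\le Le^{\kappa|x|^2}
\ee
with a deterministic constant $L$. Here $\kappa>0$ is small, depending on $d,\la,\La,J$. For $0\le t\le T$ put $v(\cdot,t)=\Ga_A(\cdot,T-t)*h$. Then $v$ satisfies (\ref{test}) with $CL,2\kappa$ in place of $L,\kappa$. Let $w^*,f_0^*,f_1^*$ be the terms of the adjoint expansion of $v$. For a function $u$ and a vector field $V$ define
\begin{multline}\label{R}
\cR(u,V;h)=(w^*-v)(0)-\int u\,(w^*-v)(x,T)\,dx\\
+\int_0^T\!\!\int\big[u\,(B(z)-A):\na^2v-uf_0^*+V\cdot f_1^*\big]\,dx\,dt .
\end{multline}

\begin{lem}\label{L2}
If (\ref{test}) holds, then $\int E(x,T)h(x)dx=\cR(g,\na g;h)$ almost surely, and this variable has norm at most $CL\beta$.
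\end{lem}
\begin{proof}
We have $H^*w^*=(A-B(z)):\na^2v+f_0^*+\na\cdot f_1^*$ and $\frac d{dt}\int gw^*dx=-\int gH^*w^*dx$. We integrate over $(t_1,t_2)$ and let $t_1\downarrow0$, $t_2\uparrow T$. The boundary terms converge in $L^2(\Om)$, because the translation group is strongly continuous. Since $v(0)=\int\Ga_A(x,T)h(x)dx$, we obtain the identity.

The terms of (\ref{R}) which do not involve $\na g$ have norm at most $CL\beta$, by the Gaussian bound and Lemma \ref{L1}. For the last term we apply the Schwarz inequality in $(x,t)$ on the slab $r^2\le t\le4r^2$. By (\ref{gradg}) this slab contributes at most $CL\beta r$, and we sum over dyadic $r$.
\end{proof}

Interpolating this estimate with the H\"older estimate bounds $E$ only by a power of $\beta$. The next lemma recovers the first power.
\begin{lem}\label{L3}
For $t\in J$ and $x\in\R^d$ we have $\|E(x,t)\|\le C\beta e^{-c|x|^2}$.
\end{lem}
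\begin{proof}
For $p\ge2$ let $(\ast_p)$ be the statement that for every $J$ there are $C,c$ with $\langle|E(x,t)|^p\rangle\le C\beta^2e^{-c|x|^2}$ for $t\in J$.

If $0<r\le1$, then $h=\Ga_A(x-\cdot,r^2)$ satisfies (\ref{test}) with $L=Cr^{-d-4}e^{-c|x|^2}$. By H\"older continuity, $|E(x,t)-\int E(y,t)h(y)dy|\le C_2r^\al$. So Lemma \ref{L2} gives
\[
P(|E(x,t)|>2C_2r^\al)\le Cr^{-2d-8-2\al}\beta^2e^{-c|x|^2}.
\]
We may take $C_2\ge\sup|E|$, and then $(\ast_p)$ follows for $p>2+(2d+8)/\al$.

It remains to show that $(\ast_{2p})$ implies $(\ast_p)$ for $p\ge2$. Put $z=(x,t)$, $s=t/2$ and $\mathcal E(y)=G(x,t;y,s)-\Ga_A(x-y,s)$. By the Chapman--Kolmogorov equation, $E(z)=I_1+I_2+I_3$, where
\be\label{split}
I_1=\int\Ga_A(x-y,s)E(y,s)dy,\quad I_2=\int\mathcal E(y)\Ga_A(y,s)dy,\quad I_3=\int\mathcal E(y)E(y,s)dy .
\ee
There are two expressions for $\mathcal E$:
\begin{align}
\mathcal E(y)&=E(x-y,s)\circ\tau_{(y,s)}+(\Ga_{A(y,s)}-\Ga_A)(x-y,s)\label{E1}\\
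&=\tilde E(x-y,s)\circ\tau_z+(\Ga_{A(z)}-\Ga_A)(x-y,s).\label{E2}
\end{align}
Lemma \ref{L2} gives $\|I_1\|\le C\beta e^{-c|x|^2}$. The same bound for $I_2$ follows from (\ref{E2}), Lemma \ref{L1}(b) and Lemma \ref{L2} for $\tilde E$. Both variables are bounded, so their $p$th moments are at most $C\beta^2e^{-c|x|^2}$.

By $(\ast_{2p})$ and (\ref{E1}), the $L^{2p}(\Om)$ norms of $E(y,s)$ and $\mathcal E(y)$ are at most $C\beta^{1/p}e^{-c|y|^2}$ and $C\beta^{1/p}(1+|y|)e^{-c|x-y|^2}$ respectively. Hence the $L^p(\Om)$ norm of $I_3$ is at most $C\beta^{2/p}e^{-c|x|^2}$. This proves $(\ast_p)$, and finitely many steps lead to $(\ast_2)$.
\end{proof}

From now on $w=\Ga_A+\Phi\na\Ga_A+S:\na^2\Ga_A$, and $f_0,f_1$ are as in (\ref{two}) with $u=\Ga_A$. Thus for $t>0$,
\be\label{gw}
H(g-w)=(\bar F(z)-A):\na^2\Ga_A-f_0-\na\cdot f_1 .
\ee
\begin{lem}\label{L4}
Let $E'=\na g-(I_d+\na\Phi)\na\Ga_A$ and $T\in J$. Then
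\begin{gather}
\int_J\!\int e^{c|x|^2}\big(\|g-w\|^2+\|\na(g-w)\|^2+\|E'\|^2\big)\,dx\,dt\le C\beta^2,\label{g1}\\
\int_0^T\!\!\int e^{c|x|^2}\big(\|E\|+\|E'\|\big)\,dx\,dt\le C\beta .\label{g2}
\end{gather}
If $h$ satisfies (\ref{test}) and $\cR_0(h)=\cR(\Ga_A,(I_d+\na\Phi)\na\Ga_A;h)$, then
\be\label{lin}
\Big\langle\Big|\int E(x,T)h(x)dx-\cR_0(h)\Big|\Big\rangle\le CL\beta^2 .
\ee
\end{lem}
\begin{proof}
The bound on $g-w$ in (\ref{g1}) follows from Lemmas \ref{L1} and \ref{L3}. Caccioppoli's inequality for (\ref{gw}) on unit cubes then bounds $\na(g-w)$. The difference $E'-\na(g-w)$ consists of fields $Y$ multiplied by derivatives of $\Ga_A$, so (\ref{g1}) holds.

For (\ref{g2}) consider the slab $4^{-n}\le t\le4^{1-n}$ with $n\ge0$. We apply Lemma \ref{L3} and (\ref{g1}) at scale $2^{-n}$. They bound the integral over the slab by $C2^{-n}\beta_{-n}$, provided $A,\Phi$ are replaced by $A_{-n},\Phi_{-n}$. By Lemma \ref{L1}(b),
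\[
\|A_{-n}-A\|+\|Z_{-n}-Z\|\le C\sum_{j=0}^n\beta_{-j}\le C2^{n/2}\beta .
\]
We first change $A_{-n}$ to $A$. Let $\pi=t^{-(d+1)/2}e^{-c|x|^2/t}$, which has integral $O(2^{-n})$ over the slab. By (\ref{bdd}), $\pi|Z_{-n}|^2$ also has integral $O(2^{-n})$ for every realization. So by the Schwarz inequality this change costs $C2^{-n}\|A_{-n}-A\|$. We then change $\Phi_{-n}$ to $\Phi$, at cost $C2^{-n}\|Z_{-n}-Z\|$. The slab contributes $C2^{-n/2}\beta$ in all, and (\ref{g2}) follows.

By Lemma \ref{L2}, each term of the difference in (\ref{lin}) is $E$ or $E'$ integrated against a field of norm at most $CL\beta(1+|z|)e^{2\kappa|x|^2}$. So (\ref{lin}) follows from (\ref{g2}) and Lemma \ref{L3}.
\end{proof}

\section{Averaged Green's Functions}
We show next that the error is of second order on average, even after multiplication by a function of $A$. This will give Theorem \ref{T3}.
\begin{lem}\label{L5}
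Let $h(M;x)$, $M\in\cK$, be deterministic. Suppose that for $j\le4$ the Lipschitz norm of $M\mapsto\na^jh(M;x)$ is at most $Le^{\kappa|x|^2}$. Then for $T\in J$,
\[
\Big|\Big\langle\int E(x,T)h(A;x)dx\Big\rangle\Big|+\Big|\Big\langle\int\tilde E(x,T)h(A;x)dx\Big\rangle\Big|\le CL\beta^2 .
\]
\end{lem}
\begin{proof}
By (\ref{lin}), the bound for $E$ reduces to estimating $\langle\cR_0(h)\rangle$. Apart from the term in $B(z)-A$, every term of $\cR_0(h)$ is an integral of expressions $Y(z)X(z)\varphi_z(A)$, where $X$ is $1$ or an entry of $Z$. The integration is at $z=0$, over $t=T$, or over $0<t<T$. The Lipschitz norm of $\varphi_z$ is at most $CL$ in the first case and $CLt^{-(d+1)/2}e^{-c|x|^2/t}$ in the others, so it is integrable. By stationarity and Lemma \ref{L1},
\[
|\langle Y(z)X(z)\varphi_z(A)\rangle|\le\{Y\}\,[\varphi_z(A(-z))X]\le C\beta^2\|\varphi_z\|_{\rm Lip}.
\]
In the remaining term we may replace $B(z)-A$ by $B(z)-B$, because $P(A\ne B)\le C\beta^2$. The second inequality of Lemma \ref{L1}(c) then applies.

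For $\tilde E$ we translate by $z=(x,T)$ and obtain
\begin{multline*}
\langle\tilde E(z)h(A;x)\rangle=\langle E(z)h(A;x)\rangle+\langle E(z)[h(A(z);x)-h(A;x)]\rangle\\
+\langle[\Ga_A(z)-\Ga_{A(z)}(z)]h(A(z);x)\rangle .
\end{multline*}
The last two terms are $O(L\beta^2e^{-c|x|^2})$ by Lemma \ref{L3} and Lemma \ref{L1}(b),(c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We have already proved (\ref{sum}), and (\ref{pq}) is Lemma \ref{L3} after scaling. In the Chapman--Kolmogorov equation we translate the intermediate point to the origin. With $*$ denoting convolution in $x$, this gives
\be\label{ck}
G_\ba(\cdot,t)=\langle g(\cdot,t-s)*\tilde g(\cdot,s)\rangle,\qquad0<s<t .
\ee
Let $\chi$ be a smooth probability density supported in $(1/4,1/2)$. Suppressing the space variable, we have for $1\le t\le4$
\be\label{exp}
G_\ba(t)-\langle\Ga_A(t)\rangle=\int\chi(s)\big\langle E(t-s)*\Ga_A(s)+\Ga_A(t-s)*\tilde E(s)+E(t-s)*\tilde E(s)\big\rangle ds .
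\ee
By Lemma \ref{L5}, the first two terms and their gradients are $O(\beta^2e^{-c|x|^2})$. By Lemma \ref{L3}, so is the third term.

To estimate the gradient of the third term, put $r=E-\Phi\na\Ga_A$ and $\tilde r=\tilde E-\tilde\Phi\na\Ga_A$. These satisfy the same bounds as $g-w$ does in (\ref{g1}). We write
\[
\na(E*\tilde E)=\na r*\tilde E+(\Phi\na\Ga_A)*\na\tilde r+\na(\Phi\na\Ga_A)*(\tilde\Phi\na\Ga_A).
\]
The Schwarz inequality bounds every contribution by $C\beta^2e^{-c|x|^2}$, except the one in which the derivative falls on $\Phi$. That one is an integral, with Gaussian weights, of terms $\langle\pa_i\Phi^j(z_1)Y(z_2)\varphi(A)\rangle$. Each of these is at most $[\varphi(A(-z_1))\pa_i\Phi^j]\{Y\}\le C\beta^2\|\varphi\|_{\rm Lip}$. We have proved (\ref{pa}).

For (\ref{pc}) let $M=\frac12\int x\otimes x\,g(x,1)dx$. We apply Lemmas \ref{L2} and \ref{L5} at the scales $2^i$, $i=0,1$, with $h$ quadratic in $x$. They give
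\[
\|M-A_i\|\le C\beta,\qquad|\langle D\varphi(A_i):(M-A_i)\rangle|\le C\beta^2\|\varphi\|_{C^2}.
\]
Since also $\|D\varphi(A_1)-D\varphi(A_0)\|\le C\beta\|\varphi\|_{C^2}$, subtraction gives $|\langle D\varphi(A_0):(A_1-A_0)\rangle|\le C\beta^2\|\varphi\|_{C^2}$. Now (\ref{pc}) follows from Taylor's formula. Only the values of $\varphi$ on $\cK$ have been used.

By (\ref{sum}) the bounded sequence $A_k$ almost surely has finitely many jumps of each size, so it converges. The limit is invariant because $\|A_k(z)-A_k\|\le C(1+2^{-k}|z|)\beta_k\to0$. Finally, (\ref{ph}) follows from (\ref{pa}) on summing (\ref{pc}) with $\varphi(M)=\na^j\Ga_M(x,t)$.
\end{proof}

\section{Variation in the Scale Parameter}
To pass from dyadic scales to a continuous parameter we need some regularity in time.
\begin{lem}\label{L6}
Let $h(x,t)$ be deterministic, with $|\pa_t^i\na^jh|\le L$ on $\R^d\times J$ for $i\le1$, $j\le2$. Then $E_h(t)=\int E(x,t)h(x,t)dx$ satisfies $\langle\|E_h\|_{H^{3/4}(J)}^2\rangle\le CL^2\beta^2$.
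\end{lem}
\begin{proof}
By (\ref{gw}) and (\ref{g1}), the function $\int(g-w)h\,dx$ satisfies this bound even in $H^1(J)$. With $\Phi'=(1-\Delta)^{-1}\Phi$, the remaining part of $E_h$ is
\[
\int\big[\Phi'(1-\Delta)(h\na\Ga_A)+S:h\na^2\Ga_A\big]dx .
\]
The multipliers which produce $\Phi'$ and $S$ from $Z$ are bounded by $C(1+|\theta|)^{-3/4}\nu(\rho)$. Hence for each $x$ the $H^{3/4}(J)$ norms of $\Phi'(x,\cdot)$ and $S(x,\cdot)$ have mean square at most $C\beta^2$. The factors multiplying them have Lipschitz norm in $t$ at most $CLe^{-c|x|^2}$. The result follows from Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let hats denote Fourier transforms in $x$, and put $\Psi(\xi,t)=\hat G_\ba(\xi,t)-\langle e^{-t\xi\cdot A\xi}\rangle$ for $1\le t\le4$. By (\ref{pa}) we have $|\na_\xi\Psi|\le C\beta^2$. We claim that
\be\label{dt}
|\pa_t\Psi(\xi,t)|\le C(1+|\xi|^2)^2\beta^2 .
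\ee
After Fourier transformation, each term in (\ref{exp}) is a convolution in time. In the first two we put the derivative on the explicit factor. Its Lipschitz norm in $A$ is bounded uniformly in $\xi$, since the time argument of $\Ga_A$ is at least $1/4$. We then apply Lemma \ref{L5}, with $h$ equal to this factor times $e^{i\xi\cdot x}$.

In the third term we may insert a smooth cutoff in the time argument of $E$. The convolution of two $H^{1/2}(\R)$ functions is $C^1$, with derivative bounded by the product of their norms. So Lemma \ref{L6} for $E$ and $\tilde E$, with $h=e^{i\xi\cdot x}$, completes the proof of (\ref{dt}).

Now $\hat G_\ba(\xi/\sqrt s,s)=\langle e^{-\xi\cdot A\xi}\rangle+\Psi(\xi/\sqrt s,s)$ for $1\le s\le4$, and the first term does not depend on $s$. By scaling,
\[
\Big|\frac d{ds}\hat G_\ba(\xi/\sqrt s,s)\Big|\le C(1+|\xi|^2)^2\frac{\beta_k^2}s,\qquad4^k\le s\le4^{k+1}.
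\]
By (\ref{sum}), the right side has integral at most $C(1+|\xi|^2)^2$ over $(0,\infty)$. The Fourier transform of $x\mapsto\langle u_\ve(x/\ve,t/\ve^2)\rangle$ is $\hat f(\xi)\hat G_\ba(\ve\xi,t/\ve^2)$. The theorem follows on setting $s=t/\ve^2$ and replacing $\xi$ by $\sqrt t\,\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Constants may now depend on $f$, and we may assume $|f|\le1/2$ and $\del\le1$. We first prove that in every environment
\be\label{first}
\langle N_\del(\mu_t:t>0)\rangle\le C\del^{-2}.
\ee
For $4^k\le t\le4^{k+1}$ write $\mu_t=\varphi(A_k)+r_k(t)$, where $\varphi(M)=\int\Ga_M(x,1)f(x)dx$. Then $r_0=E_h$ with $h=f(x/\sqrt t)$. The Sobolev inequality gives
\[
|u(t)-u(s)|^2\le C|t-s|^{1/2}\int_s^t\!\!\int_s^t\frac{|u(t')-u(s')|^2}{|t'-s'|^{5/2}}\,dt'ds' .
\]
Hence $V_2(u)+\sup|u|\le C\|u\|_{H^{3/4}}$ on $[1,4]$. By Lemma \ref{L6} and scaling, $\langle V_2(r_k)^2+\sup|r_k|^2\rangle\le C\beta_k^2$. The function $r$ which equals $r_k$ on $[4^k,4^{k+1})$ therefore has $\langle V_2(r)^2\rangle\le C$. Together with (\ref{sum}) this proves (\ref{first}). It also proves the second inequality of (\ref{jump}), since $V_r^r\le\sum_{j\ge0}2^{-jr}N_{2^{-j-1}}$.

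Next let $\ba$ be deterministic, and write $N_\del(z;I)$ for $N_\del(\mu_t^z:t\in I)$. By (\ref{gradg}), the total variation of $\mu_t^z$ on any interval $[T,4T]$ is at most $C$. So for any fixed $n$,
\be\label{few}
N_\del(z;[T,C\del^{-n}T])\le C\del^{-1}\log(2/\del)\le C\del^{-2}.
\ee
Let $Q$ have side $R$. Let $\ba'$ be the periodic extension of $\ba$ from the concentric cube of side $3R$, and let $\mu'$ be the corresponding function. For $z=(y,s)\in Q$, both $\mu_t^z$ and $\mu_t'^z$ are values at $z$ of solutions of the adjoint equation with the same data at time $s+t$. For $t\le R^2$ the two equations agree in the cylinder $\{|y'-y|\le R\}\times[s,s+t]$. On its lateral boundary both solutions are $O(e^{-cR^2/t})$. By the maximum principle, $|\mu^z_t-\mu_t'^z|\le\del/4$ when $t\le c\del R^2$. A periodic field with a uniformly distributed shift is an environment, so (\ref{first}) applies to $\ba'$. Using (\ref{few}) for the remaining times, we conclude that
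\be\label{mean}
\frac1{|Q|}\int_QN_\del(z;(0,R^2])\,dz\le C\del^{-2}\qquad\text{for every cube }Q .
\ee

The rest is a John--Nirenberg argument. Choose $M=C\del^{-2}$ so that the average in (\ref{mean}), with $\del/2$ in place of $\del$, is at most $M/2$. Select the maximal dyadic subcubes $Q'$ of $Q$ such that $N_{\del/2}(z;[R'^2,R^2])>M$ for all $z\in Q'$, where $R'$ is the side of $Q'$. They cover at most half of $Q$.

A dyadic subcube $Q''$ of side $R''$ which lies in no selected cube contains a point $z'$ with $N_{\del/2}(z';[R''^2,R^2])\le M$. By H\"older continuity of $G$, we have $|\mu_t^z-\mu_t^{z'}|\le\del/4$ for $z\in Q''$ and $t\ge C\del^{-2/\al}R''^2$. With (\ref{few}) this gives
\[
N_\del(z;[R''^2/4,R^2])\le M'=C\del^{-2},\qquad z\in Q''.
\]
Hence $N_\del(z;(0,R^2])$ is at most $M'$ outside the selected cubes, and at most $M'+1+N_\del(z;(0,R'^2])$ on a selected cube $Q'$. By iteration, the set where it exceeds $n(M'+1)$ has measure at most $2^{-n}|Q|$. This proves (\ref{jumpdet}). The first inequality of (\ref{jump}) follows on taking expectations and letting $R\to\infty$.
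\end{proof}

\section{The Diffusion Process}
For Theorem \ref{T4} we need to estimate $E$ relative to $\Ga_A$. This does not follow from Lemma \ref{L3}, because the constant in the exponent there is small.
\begin{lem}\label{L7}
For $1\le t\le4$ we have $\big\langle\int\big(\sqrt{g(x,t)}-\sqrt{\Ga_A(x,t)}\big)^2dx\big\rangle\le C\beta^2$.
\end{lem}
\begin{proof}
Fix $z=(x,t)$ and $s=t/2$. Call a random variable \emph{controlled} if it can be written as $\Ga_A(z)U_1+U_2$, where
\[
\|U_1\|\le C(1+|x|)^C\beta,\qquad\langle|U_2|\rangle\le C\beta^2e^{-c|x|^2}.
\]
It suffices to show that $E(z)$ is controlled, since then
\[
(\sqrt g-\sqrt{\Ga_A})^2\le\min(|E|,E^2/\Ga_A)\le4\Ga_AU_1^2+2|U_2| .
\]
We use the decomposition (\ref{split}). The term $I_3$ is controlled with $U_1=0$, by (\ref{E1}) and Lemma \ref{L3}.

By (\ref{lin}) we may replace $I_1$ by $\cR_0(h)$, where $h=\Ga_A(x-\cdot,s)$ and $T=s$. In this case $v(y,u)=\Ga_A(x-y,t-u)$. For $0<u\le s$ the formula for the Brownian bridge gives
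\[
\frac{\Ga_A(y,u)v(y,u)}{\Ga_A(z)}=\Ga_A\Big(y-\frac{ux}t,\,u\Big(1-\frac ut\Big)\Big)\le C\pi(y,u),\qquad\pi=u^{-d/2}e^{-c|y-ux/t|^2/u}.
\]
After decreasing $c$, derivatives of $v$ up to order four cost a factor $C(1+|x|)^4$, and the gradient of $\Ga_A(y,u)$ costs $C(1+|x|)u^{-1/2}$. So $|\cR_0(h)|/\Ga_A(z)$ is at most $C(1+|x|)^5$ times a sum of terms of the forms
\[
|Y(0)|,\quad\int\pi|Y|(y,s)\,dy,\quad\iint\pi|B(y,u)-A|,\quad\iint u^{-1/2}\pi(1+|Z|)|Y| .
\]
The first three have norm at most $C(1+|x|)\beta$. The square of the last is at most
\[
\iint u^{-\al/2}\pi(1+|Z|)^2\ \cdot\iint u^{\al/2-1}\pi|Y|^2 .
\]
By (\ref{bdd}), the slab $u\simeq r^2$ contributes at most $C(1+|x|)^dr^\al$ to the first factor, for every realization. The second factor has expectation at most $C\beta^2$. Thus $I_1$ is controlled.

Let $A'=A(z)$, and let $\tilde I_1$ be the analogue of $I_1$ for $\tilde E$. By (\ref{E2}),
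\[
I_2=\tilde I_1\circ\tau_z+\int\big(\tilde E(x-y,s)\circ\tau_z\big)(\Ga_A-\Ga_{A'})(y,s)\,dy+(\Ga_{(A+A')/2}-\Ga_A)(z).
\]
The middle term is controlled with $U_1=0$. The first term is controlled with $\Ga_{A'}$ in place of $\Ga_A$, by the previous paragraph. On the event $|A'-A|\le(1+|x|)^{-2}$ we have $\Ga_{A'}(z)\le C\Ga_A(z)$, and the last term is at most $C(1+|x|)^2|A'-A|\Ga_A(z)$. The complementary event has probability at most $C(1+|x|)^6\beta^2$, and on it we use $|I_2|\le Ce^{-c|x|^2}$. Hence $I_2$ is controlled.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Both sequences are Markov chains with positive initial and transition densities. Let $d_k(y)$ be the squared Hellinger distance between the transition densities $G(\cdot,4^{k+1};y,4^k)$ and $\Ga_{A_k}(\cdot-y,3\cdot4^k)$. We use the Kabanov--Liptser--Shiryaev extension of Kakutani's theorem \cite[Chapter VII, \S6]{sh}. It says that the law of one such chain is absolutely continuous with respect to the law of the other if $\sum_kd_k(X_{4^k})<\infty$ almost surely under the first law.

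The Hellinger distance between $\Ga_M(\cdot,t)$ and $\Ga_{M'}(\cdot,t)$ is at most $C|M-M'|$ for $M,M'\in\cK$. So Lemma \ref{L7}, translated to $(y,4^k)$, and Lemma \ref{L1}(b) give
\[
\langle d_k(y)\rangle\le C(1+2^{-k}|y|)^2\beta_k^2 .
\]
Under either law, and for every $\om$, the density of $X_{4^k}$ is at most $C2^{-kd}e^{-c|y|^2/4^k}$. Hence under either law the expectation of $\sum_kd_k(X_{4^k})$, averaged over $\om$, is at most $C\sum_k\beta_k^2\le C$. The criterion therefore holds in both directions for almost every $\om$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T5}]
We have $m'(t)=-\int\ba\na g\,dx$. By (\ref{g1}), this differs from $-\int F\na\Ga_A\,dx$ by $O(\beta)$ in $L^2(\Om\times[1,4])$. With $F'=(1-\Delta)^{-1}F$,
\[
\int F^{ij}\pa_j\Ga_A\,dx=-\int\pa_jF'^{ij}\,(1-\Delta)\Ga_A\,dx,\qquad\|\na F'\|\le\|\nu(|\xi|)F\|\le\beta .
\]
This is where the second term of $b_k$ is needed. By scaling, $\int_{4^k}^{4^{k+1}}\|m'\|^2dt\le C\beta_k^2$, and so $\int_0^\infty\|m'\|^2dt\le C$. The same holds for $\tilde m(t)=\int x\tilde g(x,t)dx$.

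Since $\langle\tilde g\rangle=G_\ba$, it follows from (\ref{ck}) that
\[
\Sigma(t+s)=\Sigma(t)+\Sigma(s)+2\sym\langle m(t)\otimes\tilde m(s)\rangle .
\]
Differentiating in $t$ and $s$ in the sense of distributions gives $\Sigma''(t+s)=2\sym\langle m'(t)\otimes\tilde m'(s)\rangle$. Thus $\Sigma''$ is a locally integrable function. Averaging over the splitting point, we have for almost every $u$
\[
|\Sigma''(u)|\le\frac Cu\int_{u/3}^{2u/3}\big(\|m'(s)\|^2+\|\tilde m'(s)\|^2\big)ds ,
\]
and hence $\int_0^\infty|\Sigma''|\le C$.

In particular $\Sigma'$ has limits at $0$ and $\infty$, and these equal the limits of $\Sigma(t)/t$. By (\ref{pa}) they are the limits of $2\langle A_k\rangle$ as $k\to\mp\infty$. To find the limit as $k\to-\infty$, note that $(4^{-k}+H^*)\Phi^*_kp=\na\cdot[(\ba(z)-\ba(0))^Tp]$. By (\ref{energy}) and strong continuity of the translations, $\|\na\Phi_k^*\|\to0$. Hence $A_k\to\sym\ba$ in $L^2(\Om)$, which completes the proof.
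\end{proof}

\section{Environments Depending on One Variable}
We finish with examples which show that the results have the right form. If $\ba=a(t)I_d$, then $g(\cdot,t)=\Ga_{\bar a_tI_d}(\cdot,t)$, where $\bar a_t=t^{-1}\int_0^ta(s)ds$. Let $\sigma_1,\sigma_2,\dots$ be independent stationary Markov processes on $\{-1,1\}$ which change sign at constant positive rates. Any function of these gives an environment which is mixing in time.

\begin{proposition}
Let $\la=1$ and $\La=3$.

(a) Let $f\in C_c^\infty(\R^d)$ be non-zero, radial and non-increasing in $|x|$. There is $c=c(f)>0$ such that for every $\del\in(0,1)$ some ergodic environment has $\langle N_{c\del}(\mu_t:t>0)\rangle\ge c\del^{-2}$.

(b) For any positive function $\epsilon(t)$ tending to $0$ as $t\to\infty$, some ergodic environment has $\limsup_{t\to\infty}t^{d/2}|G_\ba(0,t)-G_{\rm hom}(0,t)|/\epsilon(t)=\infty$.
\end{proposition}
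\begin{proof}
(a) Let $n=\lfloor\del^{-2}\rfloor$, give $\sigma_j$ the rate $L^{-2j}$, and put $a(t)=2+\sin(\del\sum_{j\le n}\sigma_j(t))$. Let $t_j=L^{2j+1}$ and $s_j=\del\sum_{j<i\le n}\sigma_i(0)$ for $0\le j\le n$. As $L\to\infty$, the processes with $i\le j$ average out over $[0,t_j]$, while the others remain constant with probability tending to $1$. So $\bar a_{t_j}-M_j\to0$ in probability, where $M_j=2+(\cos\del)^j\sin s_j$. Now
\[
|M_{j-1}-M_j|=(\cos\del)^{j-1}\sin\del\,|\cos s_j| .
\]
We have $(\cos\del)^n\ge c$, and $P(|s_j|\le3/2)\ge5/9$ because $\langle s_j^2\rangle\le1$. Hence for large $L$, each of the $n$ increments of $\bar a_{t_j}$ exceeds $c\del$ with probability at least $1/2$. Finally, $\mu_t$ is a function of $\bar a_t$ whose derivative is strictly negative on $[1,3]$.

(b) Put $a=2+\sum_{j\ge1}2^{-j}\sigma_j$. Choose $t_j\to\infty$ with $\epsilon(t_j)\le8^{-j}$. Take the rate of $\sigma_j$ so small that the variance of $\bar a_{t_j}$ is at least $4^{-j}/2$. By uniform convexity of $s^{-d/2}$ on $[1,3]$, we have $t_j^{d/2}[G_\ba(0,t_j)-G_{\rm hom}(0,t_j)]\ge c4^{-j}$.
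\end{proof}

\begin{remark}
Inequality (\ref{ph}) fails for second derivatives. Let $d=1$, and let $\ba=a(x)$ be ergodic and not constant. Then $\tilde g(x,t)=g(-x,t)$, so (\ref{ck}) gives
\[
-\pa_x^2G_\ba(0,t)=\int\chi(s)\Big\langle\int\pa_yg(y,(1-s)t)\,\pa_yg(y,st)\,dy\Big\rangle ds .
\]
It is classical that $a_{\rm hom}=\langle a^{-1}\rangle^{-1}$, and that $1+\pa_x\Phi_k\to a_{\rm hom}/a$ in $L^2(\Om)$ as $k\to\infty$. Inserting (\ref{g1}) at scale $2^k$, we find that
\[
\frac{\pa_x^2G_\ba(0,4^k)}{\pa_x^2G_{\rm hom}(0,4^k)}\ \longrightarrow\ \frac{\langle a^{-2}\rangle}{\langle a^{-1}\rangle^2}\ >\ 1 .
\]
So the estimate for second differences in \cite{cf} has no counterpart for general environments.
\end{remark}

\end{document}
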